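\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{#1.} }
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Factorization and classification of spaces of smooth functions]
{Factorization of the identity and the isomorphic classification of spaces of smooth functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a cube or a compact manifold of dimension $d\ge2$, and let $k\ge1$. We attach a diagonal
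to each operator on $C^k(M)$, and we show that the identity factors through the operator if this
diagonal is large. It follows that $C^k(M)$ is primary. By localizing the diagonal, we also prove
that the isomorphism class of $C^k(M)$ determines both $k$ and $d$. For instance, $C^1([0,1]^2)$,
$C^2([0,1]^2)$ and $C^1([0,1]^3)$ are pairwise non-isomorphic. The fact that these spaces differ
from $C[0,1]$ goes back to Grothendieck and Henkin.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $X$ be a complex Banach space. Operators are bounded and linear, and $I$ stands for the
identity. We use the following terminology:
\begin{itemize}
\item the identity \emph{factors through} an operator $T$ on $X$ if $I=STR$ for some operators $R$
  and $S$ on $X$;
\item $X$ is \emph{primary} if, in each decomposition of $X$ as a direct sum of two closed
  subspaces, one of the summands is isomorphic to $X$.
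\end{itemize}
Let $k,d\ge1$, and let $M$ be the cube $[0,1]^d$ or a compact smooth manifold of dimension $d$,
possibly with boundary. We are concerned with the space $C^k(M)$ of $k$ times continuously
differentiable functions. By a theorem of Mityagin~\cite{mityagin}, its isomorphism class depends
only on $k$ and $d$. For $d=1$ it is the class of $C[0,1]$, which is primary by a result of
Lindenstrauss and Pe{\l}czy\'nski~\cite{lp}. Two questions remain for $d\ge2$.

\begin{que}\label{q:primary}
Is $C^k(M)$ primary?
\end{que}

\begin{que}\label{q:class}
Does the isomorphism class of $C^k(M)$ determine $k$ and $d$?
\end{que}

Grothendieck~\cite{grothendieck} announced, and Henkin~\cite{henkin} proved, that $C^k(M)$ is not
isomorphic to $C[0,1]$ when $d\ge2$. Kislyakov~\cite{kislyakov} and Kwapie\'n and
Pe{\l}czy\'nski~\cite{kp} sharpened this; in particular, $C^k(M)$ has no local unconditional
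structure. These theorems separate $d=1$ from $d\ge2$. Question~\ref{q:class} is the long-standing
problem of separating the remaining spaces from each other. We refer to~\cite{pw} for a survey of the
isomorphic theory, to~\cite{ak} for recent work on primary spaces, and to~\cite{kl} for diagonal
operators on Janson--Sobolev spaces.

We prove two results, for neither of which we know an earlier proof.
\begin{itemize}
\item Question~\ref{q:primary} has a positive answer. In fact, for each operator $T$ on $C^k(M)$,
  the identity factors through $T$ or through $I-T$.
\item Question~\ref{q:class} has a positive answer for all $k\ge1$ and $d\ge2$.
\end{itemize}
They are formulated in Section~\ref{s:results} and proved in Sections~\ref{s:factor}
and~\ref{s:class}.

Theorem~\ref{t:factor} is an analogue of the theorem of Laustsen, Lechner and M\"uller~\cite{llm} that the identity on
$H^p(H^q)$ factors through each operator with large diagonal relative to the Haar system. Following
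Andrew~\cite{andrew} and Alspach, Enflo and Odell~\cite{aeo}, they test the operator on functions of
high frequency, and compress it to a complemented copy of the space on which only the diagonal
matters. We also compress to a complemented copy, but without a basis. The matrix entries of an operator are replaced by
the atoms of its representing measures, a device taken from Kalton's work on $L_p$~\cite{kalton} and
used on $C(K)$ by Weis and Werner~\cite{ww}. Our diagonal is therefore matrix-valued. High-frequency
testing shows that it is nevertheless scalar almost everywhere, and both results rest on this fact.
The wave cone used in that argument comes from compensated compactness~\cite{tartar}. The last part
of the classification depends on a theorem of De~Philippis and Rindler~\cite{dpr}.

\section{The answers to Questions~\ref{q:primary} and~\ref{q:class} are positive}\label{s:results}

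\noindent
We begin with a convenient model of $C^k(M)$. Write $B(x,r)$ for an open Euclidean ball, and let
$\Omega_d=B(0,1)\subset\R^d$. Put
\[
  n(k,d)=\binom{k+d-1}{k},\qquad E^k_d=\C^{n(k,d)},\qquad D^kf=(\partial^\alpha f)_{|\alpha|=k},
\]
where $E^k_d$ carries the Euclidean norm. Let $X^k_d$ be the separable Banach space of all
$f\in C^k(\R^d)$ that vanish outside $\Omega_d$, normed by
\[
  \|f\|=\sup_x|D^kf(x)|.
\]
It is isomorphic to $C^k(M)$; see Lemma~\ref{l:decomp}. For positive integers $k,d,l,m$ we abbreviate
\[
  X=X^k_d,\qquad E=E^k_d,\qquad Y=X^l_m,\qquad F=E^l_m.
\]
The letter $C$ denotes constants that depend only on these four integers.

Fix $\chi\in C_c^\infty(\Omega_d)$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1/2)$. For $P\in E$ and
$B(x,r)\subset\Omega_d$, set
\[
  \psi_{P,x,r}(z)=\chi\Bigl(\frac{z-x}r\Bigr)\sum_{|\alpha|=k}\frac{P_\alpha}{\alpha!}(z-x)^\alpha .
\]
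Then $\|\psi_{P,x,r}\|\le C|P|$, and $D^k\psi_{P,x,r}=P$ on $B(x,r/2)$. Given an operator
$T\colon X\to Y$ and points $x\in\Omega_d$, $y\in\Omega_m$, we define the \emph{entry}
$T[y,x]\colon E\to F$ by
\begin{equation}\label{e:entry}
  T[y,x]P=\lim_{r\to0}D^l(T\psi_{P,x,r})(y).
\end{equation}
The limit exists by Lemma~\ref{l:atoms}. When $Y=X$, we call $x\mapsto T[x,x]$ the \emph{diagonal}
of~$T$.

\begin{thm}\label{t:factor}
Let $d\ge2$, and let $T$ be an operator on $X$.
\begin{enumerate}[(i)]
\item There is a function $\lambda_T\in L^\infty(\Omega_d)$ such that $T[x,x]=\lambda_T(x)I$ for
  almost every $x$.
\item If $|\lambda_T|\ge\delta>0$ almost everywhere on some ball in $\Omega_d$, then $I=STR$ with
  $\|R\|\|S\|\le C/\delta$.
\item In every case, $I=STR$ or $I=S(I-T)R$ with $\|R\|\|S\|\le C$.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:primary}
Let $d\ge2$. Then $C^k(M)$ is primary. The operators through which the identity does not factor form
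the unique maximal ideal of the algebra of operators on $C^k(M)$.
\end{cor}

\begin{thm}\label{t:class}
Let $M$ and $M'$ be cubes or compact smooth manifolds of dimensions $d\ge2$ and $m\ge1$, and let
$k,l\ge1$.
\begin{enumerate}[(i)]
\item If $C^k(M)$ is isomorphic to a complemented subspace of $C^l(M')$, then $n(k,d)\le n(l,m)$. If
  moreover $n(k,d)=n(l,m)$, then $d\le m$.
\item $C^k(M)$ is isomorphic to $C^l(M')$ if and only if $k=l$ and $d=m$.
\end{enumerate}
\end{thm}

The case $m=1$ recovers the theorem of Grothendieck and Henkin. The second sentence of~(i) is needed
because of coincidences such as $n(2,2)=n(1,3)$. We do not determine all pairs for which a
complemented embedding exists, and our proofs do not apply to the Sobolev spaces $W^{k,1}$.

\section{The wave cone and its consequences}\label{s:tools}

\noindent
This section provides three tools: representing measures, complemented copies of $X$ that live in
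small balls, and a constraint on the entries of an operator. We write $|K|$ for the Lebesgue measure
of a set $K$, and $|\mu|$ for the variation of a measure $\mu$.

\subsection{Representing measures}

The map $D^k$ embeds $X$ isometrically in $C_0(\Omega_d;E)$. Let $L$ be an operator from $X$ to a
finite-dimensional Euclidean space $G$. By the theorems of Hahn--Banach and Riesz, there is a measure
$\mu$ on $\Omega_d$, with values in the linear maps from $E$ to $G$, such that
\[
  Lf=\int\dif\mu(z)\,D^kf(z),\qquad f\in X.
\]
Its total variation can be taken to be at most $\|L\|$ times a constant depending on $\dim G$. We say
that $\mu$ \emph{represents} $L$. Such a measure need not be unique, but its atoms are.

\begin{lem}\label{l:atoms}
Let $\mu$ represent $L$, and let $x\in\Omega_d$. Then $L\psi_{P,x,r}\to\mu(\{x\})P$ as $r\to0$.
Moreover, if $f\in X$ and $\supp f\subset B(x,\rho)$, then
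\begin{equation}\label{e:tail}
  |Lf-\mu(\{x\})D^kf(x)|\le|\mu|\bigl(B(x,\rho)\setminus\{x\}\bigr)\,\|f\|,
\end{equation}
and the coefficient of $\|f\|$ tends to $0$ as $\rho\to0$.
\end{lem}

\begin{proof}
The functions $D^k\psi_{P,x,r}$ converge boundedly and pointwise to $P\mathbf 1_{\{x\}}$, which gives
the first claim. The remaining claims hold because $|\mu|$ is a finite measure and the punctured
balls decrease to the empty set.
\end{proof}

Apply the lemma to $Lf=D^l(Tf)(y)$. We see that~\eqref{e:entry} exists and is bounded by
$C\|T\||P|$. We also see that, for fixed $y$, the entry $T[y,x]$ vanishes for all but countably many
$x$. The entries form a Borel function of $(x,y)$, since the expression under the limit
in~\eqref{e:entry} is continuous in $(x,y)$.

\subsection{Local copies of the space}

\begin{lem}\label{l:local}
Let $V$ be a ball whose closure lies in $\Omega_d$. There are operators $J_V$ and $Q_V$ on $X$ such
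that $J_V$ is an isometry, $\supp J_Vf\subset V$ for all $f\in X$, $Q_VJ_V=I$, and
\begin{equation}\label{e:osc}
  \|Q_Vg\|\le C\sup_{z,z'\in V}|D^kg(z)-D^kg(z')|,\qquad g\in X.
\end{equation}
\end{lem}

\begin{proof}
Reflection~\cite{hestenes} gives a linear extension operator $\mathcal E$, bounded in the
$C^k$-norms, from the shell $\{1\le|z|\le2\}$ to the ball $\{|z|\le2\}$. Fix a point $a$ with
$|a|=3/2$. For a $C^k$-function $g$ on this ball, let $g_0$ be $g$ minus its Taylor polynomial of
degree $k$ at $a$. Define
\[
  Qg=g_0-\mathcal E\bigl(g_0|_{\{1\le|z|\le2\}}\bigr),
\]
extended by zero. Then $Qg\in X$, and $Qf=f$ for $f\in X$. By Taylor's formula, $\|Qg\|$ is at most
$C$ times the oscillation of $D^kg$ on the ball. For $V=B(v,2r)$, it remains to put
\[
  J_Vf=r^kf\Bigl(\frac{\cdot-v}{r}\Bigr),\qquad Q_Vg=Q\bigl(r^{-k}g(v+r\,\cdot)\bigr).\qedhere
\]
\end{proof}

Recall Pe{\l}czy\'nski's decomposition method~\cite{pelczynski}: if $Z\cong c_0(Z)$, and each of the
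spaces $Z$ and $W$ is isomorphic to a complemented subspace of the other, then $W\cong Z$. The next
lemma is known (compare~\cite{mityagin}), and we include its short proof.

\begin{lem}\label{l:decomp}
We have $X\cong c_0(X)\cong C^k(M)$.
\end{lem}

\begin{proof}
Choose disjoint balls $V_j$ with closures in $\Omega_d$. Their radii tend to $0$. The map
$(f_j)\mapsto\sum_jJ_{V_j}f_j$ embeds $c_0(X)$ isometrically in $X$. By~\eqref{e:osc} and the uniform
continuity of $D^kg$, the map $g\mapsto(Q_{V_j}g)_j$ is bounded from $X$ to $c_0(X)$, and it is a left
inverse of this embedding. The decomposition method with $Z=c_0(X)$ gives $X\cong c_0(X)$.

Using $J_V$ and $Q_V$ in a chart, we see that $X$ is isomorphic to a complemented subspace of
$C^k(M)$. Conversely, extend functions across the boundary of $M$ by reflection, and apply a smooth
partition of unity. This embeds $C^k(M)$ as a complemented subspace of a finite power of $X$. A
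second application of the decomposition method completes the proof.
\end{proof}

\subsection{High-frequency testing}

For $\xi\in\R^d$, write $\xi^k=(\xi^\alpha)_{|\alpha|=k}\in E$. The \emph{wave cone} is the closed set
\[
  \Lambda^k_d=\{c\,\xi^k : c\in\C,\ \xi\in\R^d\}.
\]
The Fourier transform of a derivative $D^kf$ takes its values in $\Lambda^k_d$.

\begin{lem}\label{l:wave}
Let $T\colon X\to Y$ be an operator and $K\subset\Omega_m$ a Borel set. Let
$\varphi\colon K\to\Omega_d$ be a Borel map under which preimages of Lebesgue null sets are Lebesgue
null. Then
\[
  T[y,\varphi(y)]\,\Lambda^k_d\subset\Lambda^l_m\qquad\text{for almost every }y\in K.
\]
\end{lem}

\begin{proof}
Write $A(y)=T[y,\varphi(y)]$ and $\Lambda=\Lambda^l_m$. Since $\Lambda$ is a closed cone, it is enough
to fix $\xi$ with $|\xi^k|=1$ and to prove that $A(y)\xi^k\in\Lambda$ almost everywhere. Suppose that
this fails. Then, for some $\delta>0$, the distance from $A(y)\xi^k$ to $\Lambda$ is at least $\delta$
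on a set of positive measure. Put $\varepsilon=\delta/17$. We can find $P\in F$ and a Borel set
$K_1\subset K$ of positive measure such that
\[
  \dist(P,\Lambda)\ge\delta,\qquad |A(y)\xi^k-P|\le\varepsilon\quad(y\in K_1).
\]

\step{Removing the other entries}
Let $B(q,r)$ be a ball with rational centre and radius, and with closure in $\Omega_d$. Consider the
set of those $y\in K_1$ for which $\varphi(y)\in B(q,r/2)$ and
\begin{equation}\label{e:good}
  |D^l(Tf)(y)-A(y)D^kf(\varphi(y))|\le\varepsilon\|f\|
  \quad\text{whenever } f\in X,\ \supp f\subset\overline{B(q,r)}.
\end{equation}
These sets are Borel because $X$ is separable, and they cover $K_1$ by~\eqref{e:tail}. Hence one of
them, say $K_2$, has positive measure. We fix the corresponding $q$ and $r$.

\step{Testing on waves}
For $N\in\mathbb N$, set
\[
  f_N(x)=(iN)^{-k}\chi\Bigl(\frac{x-q}r\Bigr)\ee^{iN\xi\cdot x},\qquad g_N=Tf_N,\qquad
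  u_N=\mathbf 1_{K_2}\,\ee^{iN\xi\cdot\varphi}.
\]
We have $D^kf_N(x)=\ee^{iN\xi\cdot x}\xi^k$ on $B(q,r/2)$, and $\|f_N\|\le2$ for large $N$. For such
$N$, inequality~\eqref{e:good} shows that $|D^lg_N-Pu_N|\le3\varepsilon$ on $K_2$. Outside $K_2$, the
same quantity is at most $2\|T\|$. By Lebesgue's density theorem there is a cube
$\Delta\subset\Omega_m$, independent of $N$, such that $|\Delta\setminus K_2|\le|\Delta|/4$ and
\begin{equation}\label{e:close}
  \|D^lg_N-Pu_N\|_{L^2(\Delta)}\le4\varepsilon|\Delta|^{1/2}.
\end{equation}
The image under $\varphi$ of an absolutely continuous measure on $K_2$ is absolutely continuous. Thus
$u_N\to0$ weakly in $L^2$, by the Riemann--Lebesgue lemma.

\step{Passing to the limit}
Along a subsequence, $g_N$ converges in $C^{l-1}$ to a function $g$, and $D^lg_N$ converges weakly in
$L^2$ to the distributional derivative $D^lg$. By~\eqref{e:close},
\[
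  \|D^lg\|_{L^2(\Delta)}\le4\varepsilon|\Delta|^{1/2}.
\]
Choose $\theta\in C_c^\infty(\Delta)$ with $0\le\theta\le1$ which equals $1$ on at least half of
$\Delta$, and put $w_N=\theta(g_N-g)$. By the Leibniz rule, $D^lw_N-\theta D^l(g_N-g)\to0$ uniformly.
Therefore
\[
  \limsup_N\|D^lw_N-P\theta u_N\|_{L^2(\R^m)}\le8\varepsilon|\Delta|^{1/2}.
\]
On the other hand, the Fourier transform of $D^lw_N$ takes values in $\Lambda$, and
$\dist(cP,\Lambda)\ge|c|\delta$ for all $c\in\C$. Plancherel's theorem gives
\[
  \|D^lw_N-P\theta u_N\|_{L^2(\R^m)}\ge\delta\|\theta u_N\|_{L^2(\R^m)}\ge\frac\delta2|\Delta|^{1/2}.
\]
Hence $\delta\le16\varepsilon$, which contradicts the choice of $\varepsilon$.
\end{proof}

\begin{lem}\label{l:scalar}
Let $d\ge2$, and let $T$ be an operator on $X$. Then $T[x,x]$ is a scalar multiple of the identity
for almost every $x\in\Omega_d$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{l:wave}, with $\varphi(x)=x$, to the operators $T+cI$, where $c$ runs through a
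countable dense subset of $\C$. For almost every $x$, the matrix $A=T[x,x]$ then satisfies
\[
  A\xi^k+c\,\xi^k\in\Lambda^k_d,\qquad \xi\in\R^d,\ c\in\C.
\]
Fix $\xi\ne0$. Taking $c=0$, we may write $A\xi^k=a\eta^k$ with $a\in\C$ and $\eta\in\R^d$. If
$a\ne0$, the choice $c=ia$ shows that $\eta^k+i\xi^k$ is a complex multiple of a real vector. The real
vectors $\eta^k$ and $\xi^k$ are then linearly dependent. In either case, $\xi^k$ is an eigenvector
of $A$.

The corresponding eigenvalue depends continuously on $\xi$ and takes only finitely many values. Since
$\R^d\setminus\{0\}$ is connected, it is constant. Finally, the vectors $\xi^k$ span $E$, because the
monomials $\xi^\alpha$ are linearly independent functions.
\end{proof}

\section{Proof of Theorem~\ref{t:factor}}\label{s:factor}

\noindent
Part~(i) is Lemma~\ref{l:scalar}. For the other parts, we compress $T$ to one of the copies of $X$
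provided by Lemma~\ref{l:local}.

\begin{proof}[Proof of Theorem~\ref{t:factor}]
Write $\Omega=\Omega_d$.

\step{Overview}
Let $U_0\subset\Omega$ be a ball, let $\mathcal N$ be a null set, and let $\varepsilon>0$. We shall
find a point $x_0\in U_0\setminus\mathcal N$ and a ball $V$ such that
\begin{equation}\label{e:compress}
  \|Q_VTJ_V-\lambda I\|\le C\varepsilon,\qquad\text{where }\lambda=\lambda_T(x_0).
\end{equation}

\step{Preparation}
For $j\in\mathbb N$, let $G_j$ be the set of all $x\in\Omega$ such that
\begin{equation}\label{e:baire}
  |D^k(Tf)(x)|\le\varepsilon\|f\|
  \quad\text{whenever } f\in X,\ \supp f\subset B(x,1/j),\ x\notin\supp D^kf.
\end{equation}
For fixed $f$, the two conditions on the supports are open conditions on $x$, and $D^k(Tf)$ is
continuous. Hence $G_j$ is relatively closed in $\Omega$. By~\eqref{e:tail}, these sets cover
$\Omega$. Baire's theorem yields an index $j$ and a ball $U=B(u,\rho)\subset U_0\cap G_j$ with
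$2\rho<1/j$.

\step{Reduction to the diagonal}
Let $f\in X$ with $\supp f\subset U$, and let $x\in U$. Put $P=D^kf(x)$, and let $p$ be the Taylor
polynomial of degree $k$ of $f$ at $x$. For small $r$, define
\[
  f_r=\chi\Bigl(\frac{\cdot-x}r\Bigr)(f-p)+\psi_{P,x,r}.
\]
For $|\gamma|\le k$ we have $\partial^\gamma(f-p)=o(r^{k-|\gamma|})$ on $B(x,r)$. The first summand
therefore tends to $0$ in $X$ as $r\to0$, and so $D^k(Tf_r)(x)\to T[x,x]P$.

The function $f-f_r$ is supported in $U\subset B(x,1/j)$, and on $B(x,r/2)$ it is a polynomial of
degree less than $k$. Thus~\eqref{e:baire} applies to it. Letting $r\to0$, we obtain
\begin{equation}\label{e:diag}
  |D^k(Tf)(x)-T[x,x]D^kf(x)|\le C\varepsilon\|f\|,\qquad x\in U,\ \supp f\subset U.
\end{equation}

\step{Stabilizing the diagonal}
Define a continuous matrix function $H$ by
\[
  H(x)P=D^k(T\psi_{P,u,\rho})(x).
\]
Taking $f=\psi_{P,u,\rho}$ in~\eqref{e:diag}, we find that $\|H(x)-T[x,x]\|\le C\varepsilon$ on
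$B(u,\rho/2)$. By part~(i), we can choose $x_0\in B(u,\rho/2)\setminus\mathcal N$ such that
$T[x_0,x_0]=\lambda I$, where $\lambda=\lambda_T(x_0)$. Let $V$ be a ball around $x_0$, with closure
in $B(u,\rho/2)$, on which $\|H(x)-H(x_0)\|\le\varepsilon$. Then $\|T[x,x]-\lambda I\|\le C\varepsilon$
on $V$. Together with~\eqref{e:diag}, this gives
\[
  \sup_V|D^k(Tf-\lambda f)|\le C\varepsilon\|f\|,\qquad \supp f\subset V.
\]
Now~\eqref{e:compress} follows from Lemma~\ref{l:local}.

\step{Conclusion}
For~(ii), let $U_0$ be the given ball, and let $\mathcal N$ be the subset of $U_0$ where
$|\lambda_T|<\delta$. Choose $\varepsilon$ so that the right-hand side of~\eqref{e:compress} is at
most $\delta/2$. Then $W=Q_VTJ_V$ is invertible with $\|W^{-1}\|\le2/\delta$, and we take $R=J_V$ and
$S=W^{-1}Q_V$.

For~(iii), note that~\eqref{e:compress} also bounds the norm of $Q_V(I-T)J_V-(1-\lambda)I$. One of the
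numbers $\lambda$ and $1-\lambda$ has modulus at least $1/2$, so the same argument applies with
$\delta=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:primary}]
By Lemma~\ref{l:decomp}, we may work in $X$. Let $T$ be a projection on $X$. After exchanging $T$ and
$I-T$ if necessary, we have $I=STR$. Then $TR$ embeds $X$ as a complemented subspace of the range of
$T$. Since $X\cong c_0(X)$, the decomposition method shows that this range is isomorphic to $X$.

The second assertion follows by an observation of Dosev and Johnson~\cite{dj}. The set in question is
stable under multiplication from either side, omits $I$, and contains every proper ideal. If
$I=S(T_1+T_2)R$, then the identity factors through $ST_1R$ or through $I-ST_1R=ST_2R$, and hence
through $T_1$ or $T_2$. So the set is also stable under addition.
\end{proof}

\section{Proof of Theorem~\ref{t:class}}\label{s:class}

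\noindent
Besides Lemmas~\ref{l:wave} and~\ref{l:scalar}, we need the following result.

\begin{thm}[De Philippis and Rindler {\cite[Theorem~1.1]{dpr}}]\label{t:dpr}
Let $\mu$ be an $\R^s$-valued Radon measure on an open subset of $\R^m$. Suppose that
$\sum_{|\beta|=l}A_\beta\partial^\beta\mu=0$ in the sense of distributions, where the $A_\beta$ are
constant real matrices. Then, almost everywhere with respect to the singular part of $|\mu|$,
\[
  \frac{\mathrm d\mu}{\mathrm d|\mu|}(y)\in\bigcup_{|\eta|=1}\ker\sum_{|\beta|=l}\eta^\beta A_\beta .
\]
\end{thm}

We apply it to several measures at once, as is done for currents in~\cite{dpr}.

\begin{proof}[Proof of Theorem~\ref{t:class}]
By Lemma~\ref{l:decomp}, the hypothesis of~(i) provides operators $T\colon X\to Y$ and
$S\colon Y\to X$ with $ST=I$.

\step{Overview}
We express the diagonal of $ST$ as an integral of linear maps on $E$, each of which factors through
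$F$. By inserting multiplication operators between $S$ and $T$, we show that the integrand is itself
scalar. This gives $\dim E\le\dim F$. When the dimensions agree, Theorem~\ref{t:dpr} allows us to
apply Lemma~\ref{l:wave} to an invertible entry of $T$.

\step{Preparation}
For each $x\in\Omega_d$, the map $g\mapsto D^k(Sg)(x)$ on $Y$ is represented by a measure $\sigma_x$
on $\Omega_m$ of total variation at most $C\|S\|$. The measures satisfying this bound form a
weak*-compact metrizable space. The set of pairs $(x,\sigma)$ in which $\sigma$ represents the map at
$x$ is closed, and its sections are compact and non-empty. We may therefore choose
$x\mapsto\sigma_x$ to be Borel~\cite[Theorem~18.18]{kechris}. Take the polar decomposition
\[
  \dif\sigma_x(y)\dif x=\Theta(x,y)\dif\pi(x,y).
\]
Here $\pi$ is a finite positive measure on $\Omega_d\times\Omega_m$ whose first marginal is absolutely
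continuous, and $\Theta$ is a bounded Borel function whose values are linear maps from $F$ to $E$.

\step{Localizing the diagonal}
Fix a countable dense subset of $\Omega_m$. For each $y$ in it, a measure representing
$f\mapsto(Tf)(y)$ has only countably many atoms. Let $x\in\Omega_d$ be different from all these
atoms, and let $P\in E$. By Lemma~\ref{l:atoms}, $T\psi_{P,x,r}\to0$ on the dense set as $r\to0$.
These functions are bounded in $Y$, so they tend to $0$ in $C^{l-1}$ by the Arzel\`a--Ascoli theorem.

For $h\in C_c^\infty(\R^m)$, define an operator on $X$ by $W_hf=S(h\cdot Tf)$. For $x$ as above, the
Leibniz rule gives
\[
  D^l(h\cdot T\psi_{P,x,r})(y)\to h(y)\,T[y,x]P
\]
boundedly for all $y\in\Omega_m$. By dominated convergence,
\[
  W_h[x,x]=\int h(y)\dif\sigma_x(y)\,T[y,x]
\]
for all but countably many $x$. Consequently, for every bounded Borel function $a$ on $\Omega_d$,
\begin{equation}\label{e:localized}
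  \int a(x)\,W_h[x,x]\dif x=\int a(x)h(y)\,\Theta(x,y)T[y,x]\dif\pi(x,y).
\end{equation}

\step{Comparing the dimensions}
By Lemma~\ref{l:scalar}, the left-hand side of~\eqref{e:localized} is a scalar matrix for all $a$ and
$h$. The products $a(x)h(y)$ determine finite measures on $\Omega_d\times\Omega_m$. It follows that
$\Theta(x,y)T[y,x]$ is a scalar matrix for $\pi$-almost every $(x,y)$.

If $a=1$, and $h=1$ on $\Omega_m$, then $W_h=I$ and the left-hand side equals $|\Omega_d|I$. Hence the
Borel set
\[
  Z=\bigl\{(x,y) : \Theta(x,y)T[y,x]\text{ is a non-zero multiple of the identity on }E\bigr\}
\]
satisfies $\pi(Z)>0$. On $Z$, the entry $T[y,x]\colon E\to F$ is injective. This proves that
$n(k,d)\le n(l,m)$.

\step{The case of equality}
From now on assume that $n(k,d)=n(l,m)$. Then $\Theta(x,y)$ and $T[y,x]$ are invertible on $Z$. For
each $y$, only countably many $x$ satisfy $(x,y)\in Z$. By the Lusin--Novikov
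theorem~\cite[Theorem~18.10]{kechris}, $Z$ is a countable union of Borel graphs over the second
variable. We can thus choose a Borel set $K\subset\Omega_m$ and a Borel map
$\varphi\colon K\to\Omega_d$ such that
\[
  \Gamma=\{(\varphi(y),y) : y\in K\}\subset Z,\qquad \pi(\Gamma)>0.
\]
Let $\nu$ be the second marginal of $\pi$, and disintegrate $\dif\pi=\dif\pi^y(x)\dif\nu(y)$. Set
\[
  K_0=\{y\in K : \pi^y(\{\varphi(y)\})>0\}.
\]
The second marginal $\nu_\Gamma$ of $\pi|_\Gamma$ has density $\pi^y(\{\varphi(y)\})\mathbf 1_K(y)$
with respect to $\nu$. We claim that $\nu|_{K_0}$, and hence $\nu_\Gamma$, is absolutely continuous
with respect to Lebesgue measure. The next two steps prove this.

\step{Divergence-free fields}
Call a row vector field $v=(v_\alpha)_{|\alpha|=k}\in C_c^\infty(\Omega_d;E^*)$
\emph{divergence-free} if $\sum_\alpha\partial^\alpha v_\alpha=0$. For such a field, put
\[
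  b_v(y)=\int v(x)\Theta(x,y)\dif\pi^y(x)\in F^*.
\]
For $g\in C_c^\infty(\Omega_m)$, integration by parts gives
\[
  \int b_v(y)D^lg(y)\dif\nu(y)=\int v(x)D^k(Sg)(x)\dif x=0.
\]
In other words,
\begin{equation}\label{e:divfree}
  \sum_{|\beta|=l}\partial^\beta\bigl((b_v)_\beta\,\nu\bigr)=0\qquad\text{on }\Omega_m.
\end{equation}

We now construct enough such fields. Given $\alpha$ with $|\alpha|=k$, pick $i$ with $\alpha_i\ge1$.
Pick also $j\ne i$, which is possible because $d\ge2$. Let $\alpha'$ arise from $\alpha$ by lowering
the $i$th entry and raising the $j$th entry by one. With $w(z)=z_j\chi(z)$, let $v^\alpha$ be the field
whose only non-zero components are
\[
  v^\alpha_\alpha=\partial_jw,\qquad v^\alpha_{\alpha'}=-\partial_iw.
\]
It is divergence-free, and on $B(0,1/2)$ it equals the coordinate functional $e_\alpha^*$. Let
$\mathcal V$ be the countable family of all fields $v^\alpha((\cdot-q)/r)$, where $q$ and $r$ are
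rational and $B(q,r)\subset\Omega_d$.

Let $y\in K_0$. If $r\to0$ and $|q-\varphi(y)|<r/2$, these fields converge boundedly and pointwise to
$e_\alpha^*\mathbf 1_{\{\varphi(y)\}}$. The corresponding vectors $b_v(y)$ converge to
\[
  \pi^y(\{\varphi(y)\})\;e_\alpha^*\,\Theta(\varphi(y),y).
\]
As $\alpha$ varies, these limits span $F^*$, because $\Theta(\varphi(y),y)$ is invertible. Since $F^*$
is finite-dimensional, the vectors $b_v(y)$, $v\in\mathcal V$, already span $F^*$.

\step{Absolute continuity}
Put $n=\dim F$. By the previous step, $K_0$ is covered by countably many sets of the form
\[
  L=\{y : b_{v_1}(y),\dots,b_{v_n}(y)\text{ is a basis of }F^*\},\qquad v_1,\dots,v_n\in\mathcal V.
\]
Fix one of them. Write $b=(b_{v_1},\dots,b_{v_n})$, and regard $\mu=b\,\nu$ as a real vector measure
by separating real and imaginary parts. It satisfies the system formed by the
equations~\eqref{e:divfree} for $v_1,\dots,v_n$.

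By Theorem~\ref{t:dpr}, for almost every $y$ with respect to the singular part of $|\mu|$, there is a
unit vector $\eta\in\R^m$ such that
\[
  b_{v_1}(y)\eta^l=\dots=b_{v_n}(y)\eta^l=0.
\]
This cannot happen for $y\in L$, since $\eta^l\ne0$. Thus $|\mu|=|b|\,\nu$ is absolutely continuous on
$L$. As $b\ne0$ on $L$, the same holds for $\nu$, and the claim follows.

\step{Conclusion}
Let $K_1\subset K$ be the set where a Borel density of $\nu_\Gamma$ with respect to Lebesgue measure
is positive. Then $|K_1|>0$, and Lebesgue measure on $K_1$ is equivalent to $\nu_\Gamma$. The image of
$\nu_\Gamma$ under $\varphi$ is the first marginal of $\pi|_\Gamma$, which is absolutely continuous.
Hence Lemma~\ref{l:wave} applies to $\varphi|_{K_1}$. It yields a point $y\in K_1$ for which the
invertible map $A=T[y,\varphi(y)]$ satisfies
\[
  A\Lambda^k_d\subset\Lambda^l_m.
\]
The map $[\xi]\mapsto[\xi^k]$ from $\R P^{d-1}$ to the projective space of $E$ is continuous. It is
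also injective, because $\xi^k$ determines the polynomial $t\mapsto(\xi\cdot t)^k$. It is therefore a
homeomorphism onto the set of complex lines in $\Lambda^k_d$, and likewise for $\Lambda^l_m$. So $A$
induces a continuous injection $\R P^{d-1}\to\R P^{m-1}$. Invariance of domain gives $d\le m$, which
proves~(i).

Finally, suppose that $C^k(M)\cong C^l(M')$. By~(i) we have $n(l,m)\ge n(k,d)\ge2$, so $m\ge2$. We
may then apply~(i) in both directions, and we obtain first $n(k,d)=n(l,m)$ and then $d=m$. For
$d\ge2$, the number $n(k,d)$ is strictly increasing in $k$. Hence $k=l$. The converse implication
in~(ii) is contained in Lemma~\ref{l:decomp}.
\end{proof}

\begin{rem}
The results also hold for real-valued functions. Theorem~\ref{t:class} carries over by
complexification. If $T$ is the complexification of a real operator, then $\lambda_T$ is real. Since
$J_V$ and $Q_V$ preserve real-valued functions, so do the operators $R$ and $S$ constructed in
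Section~\ref{s:factor}.
\end{rem}

\end{document}
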